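\documentclass[leqno,12pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.2in]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{defn}[thm]{Definition}
\makeatletter\let\c@equation\c@thm\makeatother
\renewcommand{\theequation}{\thethm}
\newcommand{\R}{{\bf R}}
\newcommand{\M}{{\mathcal M}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\eps}{\varepsilon}
\newcommand{\pf}{\noindent{\bf Proof\ \ }}
\newcommand{\finpf}{\hfill$\Box$\medskip}

\begin{document}
\title{The finiteness of reflections in semi-algebraic billiards}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A billiard ball can reflect infinitely often in finite time, even on a convex table. The usual conditions excluding this behavior rely on convexity, or on smooth or transversal walls. We show that it never occurs on a semi-algebraic table, in any dimension and whatever the corners and cusps.
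\end{abstract}

\section{Introduction}
A billiard ball travels at unit speed inside a table in $\R^n$, reflecting elastically off the boundary. This rule defines the motion only as long as the reflections do not accumulate. Unfortunately they can: Halpern \cite{Ha} constructed a convex plane table, with twice continuously differentiable boundary, on which a ball reflects infinitely often in finite time.

Many conditions rule out such behavior. They cover sufficiently smooth walls with positive curvature \cite{Ha,Gr}, smooth walls with no tangent lines of infinite order \cite{MS}, and analytic walls with independent normals \cite{Ba}. They also cover polyhedral angles \cite{Si}, complements of convex obstacles \cite{BFK,BI}, and certain plane cusps \cite{Ki}. For convex cones the answer depends on smoothness, and Bialy and Mironov \cite{BM} ask which cones allow only finitely many reflections. None of these results applies to a table such as
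\[
\{(a,b,c,d)\in\R^4 : a\ge 0,~ (b-a^2)^2+c^2\le a^6,~ 0\le d\le c^2\},
\]
a curved horn with a cuspidal edge running into its tip. Could a ball reach the tip through infinitely many ever smaller bounces?

We prove that it cannot, on this or any other semi-algebraic table. The result allows two-sided mirrors and elastic impacts at corners, and it answers the question about cones in the semi-algebraic case. We do not treat subanalytic tables or curved metrics. No uniform bound on the number of reflections is possible, as the disk shows.

The proof magnifies the trajectory around a curve with coordinates in a Hardy field. The magnified motion has an almost monotone energy, in the spirit of \cite{We}, and we deduce that it converges. This holds for every such magnification, which forces the trajectory itself into a Hardy field, and hence to be smooth. The last step adapts the gluing constructions of Sj\"odin \cite{Sj} and of Aschenbrenner, van den Dries and van der Hoeven \cite{gaps}. Monotone vector fields adapted to singularities go back to Palamodov \cite{Pa}; we build ours from Lipschitz stratifications and selections. The recent preprints \cite{N1,N2} address the related question of oscillation for gradient trajectories, and we do not use them.

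\section{Counting reflections}
Manifolds are continuously differentiable submanifolds of $\R^n$. We fix finitely many disjoint semi-algebraic manifolds of dimension less than $n$, which we call {\em mirrors}.

\begin{defn}{\rm
A {\em trajectory} is a unit-speed curve $x$, defined on an interval, that is polygonal on each compact subinterval and obeys the following rule. At each vertex, $x(t)$ lies on a mirror $\M$, and the {\em impulse} $J(t)=x'(t+)-x'(t-)$ is normal to $\M$ at $x(t)$.
}\end{defn}

For a semi-algebraic billiard table, we take as mirror the smooth part of the boundary. Adding lower-dimensional strata permits impacts at corners. Our result is the following.

\begin{thm}[Finitely many reflections]\label{main}
A trajectory defined on a bounded interval has only finitely many vertices.
\end{thm}

\begin{cor}[Cones]
If each mirror is invariant under multiplication by positive scalars, then every trajectory has only finitely many vertices.
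\end{cor}

\pf
It suffices to consider a trajectory $x$ on $[1,\infty)$. The curve $y(t)=t\,x(1/t)$, for $0<t\le1$, is locally polygonal, with vertices corresponding to those of $x$ and with impulses normal to the mirrors. Since $\ip{x}{J}=0$ at each vertex, $y$ has constant speed. After rescaling time, Theorem \ref{main} applies.
\finpf

The next three sections develop the tools for Theorem \ref{main}, and the last section proves it.

\section{Comparing with Hardy germs}
A {\em Hardy field} is a field of germs of real functions at $s=+\infty$ that is closed under differentiation, which we denote by a dot. We write $f\preceq g$ for $f=O(g)$, $f\prec g$ for $f=o(g)$, and $f^\dagger=\dot f/f$. ``Integrable'' means absolutely integrable near $+\infty$.

Elements of a Hardy field are eventually monotone. Hence bounded elements have integrable derivatives, l'H\^opital's rule holds in both directions, and $f^\dagger$ has the same limit as $s^{-1}\log|f|$. Germs are {\em $K$-hardian} if they lie together in a Hardy field containing $K$. For a single germ $y$, eventually of class $C^r$ for each $r$, it suffices that $P(y)$ be eventually nonzero for each nonzero differential polynomial $P$ over $K$.

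Every Hardy field lies in a maximal one, $H$. A {\em gap} in $H$ is a partition into a nonempty lower side with no largest element and a nonempty upper side with no least element. A {\em bracket} is an interval with one endpoint on each side. The gap is {\em centered} at $c\in H$ if both sides are invariant under the maps $h\mapsto c+\lambda(h-c)$, for real $\lambda>0$. We need three facts.
\begin{itemize}
\item[(H1)] $H$ contains $\R$, is real closed, and is closed under exponentials, logarithms and primitives \cite{max}.
\item[(H2)] No continuous germ eventually exceeds each element of $H$ \cite[Theorem 5.1]{gaps}.
\item[(H3)] Given a gap with no center and a nonzero differential polynomial $P$ over $H$, there exist a bracket $[a,b]$ and $\ell\in H$ with $\ell\to\infty$ such that $P(a+(b-a)\theta)/P(a)\to1$. The convergence is uniform over functions $\theta$ obeying a fixed bound on their derivatives with respect to $\ell$, up to the order of $P$.
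\end{itemize}
For (H3), note that such a gap defines a pseudo-Cauchy sequence with no pseudolimit. The field $H$ is $\omega$-free and newtonian \cite{max}, so has no proper immediate differentially algebraic extension \cite[Theorem 14.0.2]{ADH}. Hence $P$ has Newton degree zero on a small ball around the gap \cite[\S11.4]{ADH}, which is the assertion.

Fact (H2) has a useful consequence. Given times $s_j\to\infty$ and numbers $d_j>0$, some positive $h\in H$ satisfies $h(s_j)<d_j$ for infinitely many $j$. To see this, apply (H2) to an increasing function exceeding $1/d_{j+1}$ at $s_j$.

\begin{lem}[Steering]\label{steer}
Let $K$ be a countable Hardy field. The functions $\phi_-\le\phi_+$ and $d\ge0$ below are assumed bounded in absolute value by an element of $K$.
\begin{itemize}
\item[\rm(i)] Some $K$-hardian $y$ either satisfies $\phi_-\le y\le\phi_+$ eventually, or satisfies each of $y<\phi_-$ and $y>\phi_+$ at arbitrarily large times.
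\item[\rm(ii)] Unless $d$ is eventually zero, some $K$-hardian $y>0$ satisfies $0<\limsup d/y<\infty$.
\end{itemize}
\end{lem}

\pf
Take a maximal Hardy field $H\supset K$, and suppose that no element of $H$ will serve. In case (i), call $h\in H$ lower if $h<\phi_-$ at arbitrarily large times. In case (ii), call $h$ upper if $h>0$ and $d=o(h)$. By the consequence of (H2), each rule defines a gap, centered at $0$ in case (ii). We construct $y$ by moving repeatedly across this gap.

\smallskip\noindent{\em Step 1: a chain of integrators.}
If the gap has no center, put $w_0=y$. Otherwise write $y=c\pm e^{w_0}$, where $c$ is the center, and transfer the gap to the variable $w_0$. As long as the gap for $w_i$ has a center $h_i$, write
\[
w_i=h_i\pm L_i,\qquad \dot L_i=e^{w_{i+1}},
\]
with the sign placing the gap for $L_i$ among the positive elements. Call $w_{i+1}$ lower when the primitives of $e^{w_{i+1}}$ are lower for $L_i$. This again defines a gap, invariant under adding bounded elements.

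Stop the chain at some depth $k$. Given initial values, $y$ depends monotonically on the last variable $w_k$. A solution with $w_k\in H$ is a {\em state}. By (H1), all its variables lie in $H$, on sides determined by the side of $w_k$.

\smallskip\noindent{\em Step 2: safe controls.}
We find a variable $z$ from which $y$ is obtained by the operations (H1), using finitely many elements of $H$, with the following property. For each nonzero differential polynomial $P$ there are a depth $k$ and brackets for certain variables, including $w_k$, such that the following moves are safe. Start from a state within the brackets, with $w_k=p$, choose $q$ in the last bracket, and put
\[
w_k=p+\vartheta\,(q-p),
\]
where the {\em control} $\vartheta$ has values in $[0,1]$ and vanishes up to a sufficiently large time. ``Safe'' means that, from that time on, the variables stay in their brackets and $P(z)\neq0$.

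{\em Case 1: some $w_k$ has no center.} Take $z=w_k$ and the bracket from (H3). Use controls that are smooth functions of $\ell$, with derivatives up to the order of $P$ bounded by $1$.

In the remaining cases every $w_i$ has a center, and we allow all continuous controls. Each $L_i$ then has an unbounded lower element. Otherwise $w_{i+1}$ would be lower exactly when $e^{w_{i+1}}$ is integrable. Taking a primitive $F$ of $e^{h_{i+1}}$ that tends to $0$ or $\infty$, we would find $h_{i+1}-\frac12\log|F|$ and $h_{i+1}-2\log|F|$ on opposite sides, contradicting the choice of $h_{i+1}$.

For $z=e^{w_0}$ and any $k$ exceeding the order of $P$, the expression $P(z)$ is a nonzero polynomial in $e^{w_0},\ldots,e^{w_k}$. The ratio of two of its terms has absolute value $\exp(h+\sum\alpha_iL_i)$, with $h\in H$ and a nonzero integer vector $\alpha$. Fix a small real $\epsilon>0$. Choose brackets $[a_i,b_i]$ for $L_i$, with $a_i\to\infty$, such that each of these finitely many $|h|$ is at most $\epsilon a_i$ or at least $b_i/\epsilon$. One term of $P(z)$ then dominates, provided that we maintain
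\begin{equation}\label{box}
a_i\le L_i\le b_i\quad(i\le k),\qquad L_{i+1}\le\epsilon L_i\quad(i<k).
\end{equation}
The first inequalities persist by integration, if the bracket for each $w_{i+1}$ lies in $[\log\dot a_i,\log\dot b_i]$. It remains to secure the others.

{\em Case 2: no $L_i$ has lower side closed under exponentiation.} Then $L_i$ has an unbounded lower element $a$ for which $b=e^{\sqrt a}$ is upper. Since $\dot b/b^2$ is integrable and $\dot a$ is not, the bracket $[\log\dot a,\log\dot b]$ for $w_{i+1}$ has length at most $2\sqrt a$. Thus $4\sqrt a$ is upper for $L_{i+1}$, so we can arrange $b_{i+1}\le\epsilon a_i$.

{\em Case 3: some $L_j$ has lower side closed under exponentiation.} Take $z=e^{w_j}$, and renumber so that $j=0$. Fix an unbounded lower element $a$. For increasing $L\ge a$ in $H$, a primitive of $\dot ae^L$ lies between $e^{L/2}$ and $ae^L$. We may therefore write $\dot L_i=\dot ae^{L_{i+1}}$ for all $i$, and all the $L_i$ have the same gap. Define the brackets recursively by this same equation, starting from a sufficiently small $[a_0,b_0]$; then $a_{i+1}\prec a_i$.

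Now cap the last variable, replacing $L_k$ by its minimum with $\epsilon L_{k-1}$. The inequalities (\ref{box}) persist by downward induction, because
\[
\epsilon\dot L_i-\dot L_{i+1}=\dot a\big(\epsilon e^{L_{i+1}}-e^{L_{i+2}}\big)\ge0 .
\]
Dependence on the control remains continuous and monotone. Moreover, once the uncapped $L_k$ is an element of $H$, the cap eventually becomes inactive. Indeed, it cannot stay active, since solutions of $\dot L=\dot ae^{\epsilon L}$ blow up. Nor can it be reactivated at a late time, since $\epsilon\dot ae^{L_k}>\dot L_k$.

\smallskip
In every case, a control that ends at $1$ leads to a new state, with $w_k=q$. By choosing $q$ near the gap, on either side, we can place the new state within any prescribed brackets. In Cases 2 and 3 this holds at any depth, by l'H\^opital's rule.

\smallskip\noindent{\em Step 3: the construction.}
Enlarge $K$ by the finitely many elements relating $y$ to $z$, and list its nonzero differential polynomials as $P_1,P_2,\ldots$. At stage $j$, move to a state within the brackets for $P_1\cdots P_j$, with depth (or, in Case 1, smoothness) at least $j$. Start each stage later than the last. The resulting $z$ is $K$-hardian, and hence so is $y$.

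For (i), alternate the sides, and wait in each state for a time at which $y<\phi_-$ or $y>\phi_+$, respectively.

For (ii), keep all the stages on the upper side. When moving toward the gap, $y$ stays above the upper state obtained by switching to $q$ at a fixed earlier time. Hence $d\le y$ if we start late enough. Within each stage, insert the following dip, starting at a time $T$ after which $d<y/2$. Choose $q$ on the other side, raise $\vartheta$ to $1$, wait for a time at which $d\ge y$, and return $\vartheta$ to $0$. For $\lambda\in[0,1]$, let $y_\lambda$ correspond to the control $\lambda\vartheta$. Then $y_\lambda\ge y_1$ and $d/y_1\to0$, so $\sup_{s\ge T}d/y_\lambda$ is continuous in $\lambda$. Use the value of $\lambda$ that makes it $1$, and wait for a time at which $d\ge y/2$. We obtain $\frac12\le\limsup d/y\le1$.
\finpf

\begin{prop}[A test for Hardy germs]\label{test}
Let $K$ be a countable Hardy field, and let $\Phi(s)\subset\R^n$ be a product of compact intervals, bounded in norm by an element of $K$. Suppose that whenever $\gamma=(\gamma_1,\ldots,\gamma_n)$ and $m>0$ are $K$-hardian and $\dist(\gamma,\Phi)=O(m)$, some $\theta\in\R^n$ satisfies $\dist(\gamma+\theta m,\Phi)=o(m)$. Then some $K$-hardian $\gamma$ eventually lies in $\Phi$.
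\end{prop}

\pf
Apply Lemma \ref{steer}(i) to each coordinate in turn, enlarging $K$ each time, to obtain $\gamma$. If $d=\dist(\gamma,\Phi)$ is not eventually zero, part (ii) gives $m$ with $0<\limsup d/m<\infty$. Consider the corresponding $\theta$. Each $\gamma_i$ either eventually lies in its interval, or lies on both sides of it at arbitrarily large times, in which case $\theta_i=0$. Hence $d=o(m)$, a contradiction.
\finpf

\section{Tracking a stratification}
We next construct vector fields that follow a magnified stratification while hardly increasing distances. We use two known results.

The first is the existence of {\em Lipschitz stratifications} \cite{Mo,Par}, uniformly in families \cite[\S1.3]{HY}. Given finitely many semi-algebraic subsets of a closed ball, there are closed semi-algebraic sets $Z_0\subset\cdots\subset Z_n$, with $Z_n$ the ball, having the following properties. Each $Z_k\setminus Z_{k-1}$ is empty or a $k$-manifold, and each of its components (the {\em strata}) lies in or misses each given set. Any $L$-Lipschitz field bounded by $L$ and tangent to the strata, on a set between $Z_{k-1}$ and $Z_k$, extends to a $CL$-Lipschitz tangent field on $Z_n$. If the given sets vary in semi-algebraic families, so do the $Z_k$, with a fixed constant $C$.

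The second is a selection theorem \cite{BS}, in its definable form \cite[\S3]{PR}. Consider a semi-algebraic map from a semi-algebraic pseudometric space to the affine subspaces of $\R^n$. If its restriction to each set of at most $2^{n+1}$ points has a $1$-Lipschitz selection, then it has a semi-algebraic $c_n$-Lipschitz selection. Here $c_n$ denotes constants depending only on $n$.

\begin{lem}\label{select}
For $u$ in a ball $B$, consider finitely many affine spaces $A_i(u)$, one of which is a point, and radii $r_i(u)\ge 0$, all semi-algebraic in $u$. Fix $\eta,\xi>0$. Suppose that on each set of at most $2^{n+1}+1$ points there is a map $v$ with
\[
|v(u)-v(u')|\le\eta|u-u'|+\xi,\qquad \dist\big(v(u),A_i(u)\big)\le r_i(u).
\]
Then some semi-algebraic $c_n\eta$-Lipschitz map $v$ on $B$ satisfies $\dist(v,A_i)\le c_n(r_i+\xi)$. If the data depend semi-algebraically on parameters, then so does $v$.
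\end{lem}

\pf
Give $B$ the metric $\eta|u-u'|$, and assign to each $u$ the space $\R^n$. Attach to $u$ a new point for each $i$, at distance $r_i(u)+\xi$, and assign it the space $A_i(u)$. Coordinatewise inf-convolution makes the given finite maps $c_n\eta$-Lipschitz while changing them by at most $c_n\xi$, so the selection theorem applies. In a family, translate each member so that the one-point space attached to the center of $B$ is $\{0\}$, and identify the attached points carrying these spaces.
\finpf

\begin{lem}\label{generic}
Let $g(q,r,u)$ be bounded and semi-algebraic, defined for $q$ in a semi-algebraic manifold $S$, small $r>0$, and $u$ in a ball. If $g$ is uniformly Lipschitz in $u$, then outside a lower-dimensional subset of $S$ it is locally Lipschitz in $q$, uniformly in $u$ and small $r$.
\end{lem}

\pf
Over generic $(q,r)$, the map is jointly continuous \cite[Chapter 6]{vdD}, and differentiable for generic $u$. It therefore suffices to bound $\sup_u|D_qg|$. If this is unbounded as $r\downarrow0$ for an open set of $q$, choose a semi-algebraic $u(q,r)$ along which $|D_qg|\to\infty$. (If the supremum is infinite on an open set, treat $r$ as part of $q$ and use an auxiliary parameter in its place.) By Puiseux's theorem with parameters, the bounded maps $u(q,r)$ and $g(q,r,u(q,r))$ have bounded $q$-derivatives as $r\downarrow0$, for generic $q$. This contradicts the chain rule.
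\finpf

Given a finite partition of $\R^n$ into semi-algebraic manifolds, we write $T(x)$ for the tangent space at $x$ to the manifold containing $x$.

\begin{prop}[Tracking fields]\label{track}
Fix such a partition, a closed ball $B$ centered at $0$, a number $\eta>0$, and an integer $M\ge4$.

{\rm(I)} Let $H$ be a maximal Hardy field, let $m=e^{-s}$, and let $\gamma\in H^n$ be bounded. Let $f(u)=f_2|u|^2+\ip{f_1}{u}+f_0$ have coefficients in $H$ of size $O(e^{\beta s+o(s)})$, where $0\le\beta\le2$, and fix a real $b\ge1$. Then there are an integrable $\eps>0$ in $H$ and a map $V(s,u)$, for large $s$ and $u\in B$, with the following properties. It is uniformly Lipschitz in $u$ and locally Lipschitz in $s$, with $|V|\le\eps$ and $|\partial_sV|\le\eps$, and
\begin{gather}
\ip{V(s,u)-V(s,u')}{u-u'}\le\eta|u-u'|^2, \label{mono}\\
\dist\big(\dot\gamma+m(V-u),\,T(\gamma+mu)\big)\le m^M, \label{tang}\\
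|\partial_sf+\ip{\nabla f}{V}|\le\eps+(\beta+\eta)\,|f|\,{\bf 1}_{|f|>b}. \label{pot}
\end{gather}

{\rm(II)} There is a semi-algebraic map $V(\gamma,m;u)$, defined for $\gamma\in\R^n$, $0<m<m_0(\gamma)$ and $u\in B$, that is uniformly Lipschitz in $u$, bounded by $\eta$, and satisfies {\rm(\ref{mono})} and {\rm(\ref{tang})} with $\dot\gamma=0$.
\end{prop}

\pf
We work in the real closed field $H$. A semi-algebraic statement holds there exactly when it holds for all large real $s$. Let $Z_k$ be a Lipschitz stratification of a larger ball, compatible with the magnified partition, with the set $\{f=0\}$, and with the critical point of $f$ if $f_2\neq0$. Fix a large integer $N$, and put $\rho_j=m^{j/N}$ for $1\le j\le(M+1)N$. The constants $C$ and $O(\cdot)$ in Steps 1 and 2 are independent of $N$.

\smallskip\noindent{\em Step 1: flat scales.}
Consider a point $x\in B(H)$ and an index $j$. Let $k$ be least with $\dist(x,Z_k)\preceq\rho_j$, and let $x_k$ be a nearest point of $Z_k$. Call $j$ {\em flat} at $x$ if $|x-x_k|\prec\rho_j$ and, for the tangent space $T$ to $Z_k$ at $x_k$,
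\[
\dist(z,Z_k)=\dist(z,x+T)+o(\rho_j)\quad\mbox{whenever } |z-x|\preceq\rho_j.
\]

The extension property gives tangent fields $E_1,\ldots,E_k$ that form an orthonormal basis of $T$ at $x_k$ and have Lipschitz constant $o(1/\rho_j)$. Hence, within distance $O(\rho_j)$ of $x$, the set $Z_k$ is a union of graphs over $T$ with infinitesimal slope. Thus $j$ is flat unless $\rho_j$ is comparable with $|x-x_k|$, or with the distance from $x_k$ to an isolated point of $Z_k\cap(x_k+T^\perp)$. By uniform finiteness, at most $C$ indices fail to be flat at $x$. Flatness is unaffected if $x$ moves by $o(\rho_j)$.

Define
\[
\varphi_j(z)=\min_k\big\{\tfrac12\dist(z,Z_k)^2+k\rho_j^2\big\},
\]
and let $F_j$ be its central-difference gradient with step $\rho_j/2$. Since $\varphi_j$ is $C\rho_j$-Lipschitz, $F_j$ is $C$-Lipschitz and bounded by $C\rho_j$.

Suppose that $j$ is flat at $x$, and let $\Pi_j$ be the orthogonal projection onto $T$. On the ball of radius $\rho_j$ around $x$, the function $\varphi_j$ differs by $o(\rho_j^2)$ from the quadratic $\frac12\dist(\cdot,x+T)^2+k\rho_j^2$. The difference is semiconcave, so its Lipschitz constant on the ball of radius $3\rho_j/4$ is $o(\rho_j)$. Therefore
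\begin{equation}\label{Fj}
F_j(x)-F_j(y)=(I-\Pi_j)(x-y)+o(|x-y|)\quad\mbox{if }|x-y|\prec\rho_j.
\end{equation}

Put $V_1=-\frac1N\sum_jF_j$. For any pair $x,y$, we have $\rho_j\prec|x-y|$, or $|x-y|\prec\rho_j$ with $j$ flat, for all but $C$ indices. Hence $V_1$ satisfies (\ref{mono}) with $C/N$ in place of $\eta$.

\smallskip\noindent{\em Step 2: finitely many points.}
Consider finitely many points of $B(H)$. For a pair of them, put $r=|x-y|$ and $a=\lim(-s^{-1}\log r)\in[0,\infty]$. If $a$ is finite, then
\[
\dot x-\dot y=-a(x-y)+o(r).
\]
For each $j$, the relation $a>j/N$ partitions the points into classes. On a class with base point $p$ at which $j$ is flat, define
\[
Y_j(x)=\sum_i\ip{x-p}{E_i(p_k)}\,E_i(x),
\]
using the fields from Step 1 for $p$. On the other classes put $Y_j=0$. Then $Y_j$ is tangent to the strata, and $Y_j\prec\rho_j$. Within a flat class, $Y_j(x)-Y_j(y)=\Pi_j(x-y)+o(r)$. Between different classes, $Y_j(x)-Y_j(y)=o(r)$.

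Assign to each point the velocity $v(x)=\dot x+\frac1N\sum_jY_j(x)$. By (\ref{Fj}), the increment of $F_j+Y_j$ between $y$ and $x$ is $x-y+o(r)$ for flat $j<aN$. It is $o(r)$ for $j>aN$, and $O(r)$ for the at most $C$ remaining indices. If $a\le M+1$, these increments cancel $\dot x-\dot y$ up to $O(r/N)$. If $a>M+1$, then every term is $o(m^{M+1})$. In either case
\[
|(v-V_1)(x)-(v-V_1)(y)|\le\tfrac CN|x-y|+m^{M+1}.
\]

The velocities $v(x)$ are integrable. They also satisfy $\dot\gamma+m(v(x)-x)\in T(\gamma+mx)$, since the curve $\gamma+mx$ eventually stays in one manifold of the partition.

We next check their effect on $f$. Any $L$-Lipschitz tangent field $E$ satisfies $|\ip{\nabla f}{E}|\le2L|f|$. To see this, compare $E$ with its value at the nearest point of the sphere or hyperplane $\{f=0\}$, or, if $f$ does not change sign, at the critical point, where $E$ vanishes. (We may cut off the fields $E_i$ inside the larger ball.) Thus $\ip{\nabla f}{Y_j}=O(e^{-cs}|f|)$ for some real $c>0$.

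Define $\mu=i/N$ where $e^{is/N}\le|f|<e^{(i+1)s/N}$ for an integer $i\ge1$, and $\mu=0$ elsewhere. Then $0\le\mu\le\beta$. The derivative of $f(x)\in H$ is $\partial_sf+\ip{\nabla f}{\dot x}$. It is integrable if $|f|\le b$, and otherwise its ratio to $f$ is within $1/N+o(1)$ of $\mu$. Consequently, for every positive nonintegrable $\eps\in H$,
\[
|v|\le\eps,\qquad|\partial_sf+\ip{\nabla f}{v}-\mu f|\le\eps+\tfrac2N|f|\,{\bf 1}_{|f|>b}.
\]

\smallskip\noindent{\em Step 3: selection.}
Each of the three constraints on $v$ bounds its distance to an affine space. We have thus verified the hypothesis of Lemma \ref{select} for $v-V_1$, with constants $C/N$ and $\xi=m^{M+1}$. That hypothesis is a semi-algebraic condition on $\eps$, so the admissible values of $\eps$ have an infimum in $H$. Half of a nonintegrable element is nonintegrable, so this infimum is integrable, and some integrable $\eps$ is admissible.

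Let $V$ be $V_1$ plus the resulting selection. For large $N$, and after enlarging $\eps$, we obtain (\ref{mono}), (\ref{tang}), (\ref{pot}) and $|V|\le\eps$. Here we use that $\xi|\nabla f|$ is integrable.

The map $V$ is a semi-algebraic function of $u$ and of a finite vector $q$ of elements of $H$. Choose a semi-algebraic manifold of least dimension that eventually contains $q(s)$. By Lemma \ref{generic}, $V$ is locally Lipschitz in $q$ on this manifold along $q(s)$, and hence locally Lipschitz in $s$. The supremum of $|\partial_sV|$ over points of differentiability lies in $H$, and is attained within a factor of $2$ at some $u\in B(H)$. Both $u$ and $V(s,u(s))$ are bounded elements, so they have integrable derivatives. By the chain rule the supremum is integrable. Enlarging $\eps$ again proves (I).

For (II), take $f=0$, a constant $\gamma$, and a small real constant $\eps$. All the data are then semi-algebraic in $(\gamma,m)$. By Steps 1 and 2, for each $\gamma$ the hypothesis of Lemma \ref{select} and the inequality for $V_1$ hold for all small $m$. The family version of that lemma applies.
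\finpf

\section{Bounding impulses}
A field that is tangent to the mirrors is orthogonal to every impulse. Our fields are only nearly tangent, and in a cusp the impulses need not have bounded sum, so we need an estimate. For any Lipschitz field $X(t,x)$ along a compact piece of trajectory, integration by parts gives
\begin{equation}\label{parts}
\sum\ip{J}{X}=\big[\ip{X}{x'}\big]-\int\ip{X'}{x'}\,dt,
\end{equation}
where the sum is over the vertices and $X'$ is the derivative along the trajectory.

\begin{prop}[Nearly tangent fields]\label{impulse}
Suppose that the mirrors are bounded. Then there are a finite partition of $\R^n$ into semi-algebraic manifolds and constants $C,\theta>0$ with the following property. If $X(t,x)$ is $L$-Lipschitz and bounded by $L$, where $L\ge1$, and if $\dist(X(t,x),T(x))\le\xi\le1$ everywhere, then
\[
\Big|\sum\ip{J}{X}\Big|\le CL\xi^\theta
\]
along any trajectory on a compact interval of length at most $1$.
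\end{prop}

\pf
By scaling we may take $L=1$. We construct compact semi-algebraic sets $Y_{n-1}\supset\cdots\supset Y_{-1}=\emptyset$, with $\dim Y_k\le k$, starting from the closure of the union of the mirrors. The differences $Y_k\setminus Y_{k-1}$, together with $\R^n\setminus Y_{n-1}$, will form the partition. We prove the following by downward induction on $k$.
\begin{itemize}
\item[$(*)_k$] There are $C,\theta>0$ such that $|\sum\ip JX|\le\delta^{-C}\xi^\theta$ whenever $X$ vanishes within distance $\delta\le\frac12$ of $Y_k$ and satisfies the tangency bound outside $Y_k$.
\end{itemize}
The case $k=n-1$ is trivial, and the case $k=-1$ is the result. Assume $(*)_k$. Take $V$ from Proposition \ref{track}(II), for the manifolds already constructed and any partition of $Y_k$, with $B$ of radius $2$, small $\eta$, and large $M$. Take also a Lipschitz stratification compatible with the mirrors and with $Y_k,\ldots,Y_{n-1}$.

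Choose $Y_{k-1}\subset Y_k$ containing the points of $Y_k$ in strata of dimension less than $k$, and so that the following hold on $S=Y_k\setminus Y_{k-1}$. The set $S$ is a $C^2$ manifold, and $V(\gamma,m;u)$ is defined and Lipschitz in $\gamma\in S$, locally in $\gamma$ and uniformly in $u$ and small $m$ (Lemma \ref{generic}).

Write $d=\dist(\cdot,Y_{k-1})$. By the \L ojasiewicz inequality, where $d\ge\delta/4$ all the local constants involved are bounded by powers of $1/\delta$. Below, $\lesssim$ hides such a power. We work in a tube around this part of $S$ whose radius is a power of $\delta$. There let $\pi$ be the projection onto $S$, let $\Pi$ be the orthogonal projection onto the tangent space at $\pi(x)$, and put
\[
y=x-\pi(x),\qquad w=(I-\Pi)x'.
\]
Then $|y'-w|\lesssim|y|$ along the trajectory.

The extension property gives a Lipschitz matrix field $E$ that equals $\Pi$ on this part of $S$ and whose columns are tangent to all the strata. Let $P$ be the projection onto the normal space $\ker\Pi$ along the range of $E\Pi$. It has Lipschitz constant $\lesssim1$, and $|P-(I-\Pi)|\lesssim|y|$. Applying $P$ changes a vector only by a tangent vector, so it preserves both the tangency bounds and the inner products with impulses.

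\smallskip\noindent{\em The normal velocity is small near $S$.}
Let $r_l=2^{-l}$, and take a partition of unity $\chi_l$ subordinate to the intervals $(r_l/2,2r_l)$, with $|\chi_l'|\le4/r_l$. Define
\[
G=\sum_l\chi_l(|y|)\,P\big(y-r_lV(\pi(x),r_l;\,y/r_l)\big).
\]
By (\ref{tang}), the $l$th term is within $r_l^M$ of the tangent spaces. By (\ref{mono}) and the bound $|V|\le\eta$, for small $\eta$ we have
\[
|G|\le\tfrac54|y|,\qquad\ip{G'}{x'}\ge\tfrac34|w|^2-\delta^{-C}|y|.
\]

For small $r>0$ put $\psi=(|y|+r)^{-1/4}$. Let $\zeta$ be a cutoff supported in the tube and equal to $1$ on its inner half where $d\ge\delta$. Since $G$ is normal, $\ip{G}{x'}=\ip Gw$, and so
\[
\ip{(\zeta\psi G)'}{x'}\ge\tfrac14\zeta\psi|w|^2-\delta^{-C}.
\]
Apply $(*)_k$ to each term of $\zeta\psi G$. The $l$th term contributes $\lesssim r_l^{\theta M-C}$ to the sum over impulses, where $\theta$ and the exponent $C$ here do not depend on $M$. These bounds are summable for large $M$. Hence (\ref{parts}) gives $\int\zeta\psi|w|^2\lesssim1$, and therefore
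\begin{equation}\label{normal}
\int_{|y|\le r,\ d\ge\delta}|w|\,dt\lesssim r^{1/8}.
\end{equation}

\smallskip\noindent{\em The inductive step.}
Let $X$ be as in $(*)_{k-1}$, and let $r\ge\xi$ be at most half the radius of the tube. Take a cutoff $\chi$, with Lipschitz constant $2/r$, that equals $1$ within distance $r/2$ of $Y_k$ and vanishes beyond distance $r$. By $(*)_k$, the field $(1-\chi)X$ contributes at most $r^{-C}\xi^\theta$.

The field $\chi X$ makes the same contribution as $R=\chi PX$. Since $X$ is nearly tangent to $S$, we have $|R|\lesssim r$ and $|R'|\lesssim1$. Differentiating $\Pi R=0$ gives $|\Pi R'|\lesssim r$, so $|\ip{R'}{x'}|\lesssim|w|+r$. By (\ref{parts}) and (\ref{normal}), $R$ contributes $\lesssim r^{1/8}$.

Now take $r$ to be a small positive power of $\xi$. If that value exceeds half the radius of the tube, then $\xi$ is at least a power of $\delta$, and the trivial bound from (\ref{parts}) suffices. This proves $(*)_{k-1}$.
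\finpf

\section{Excluding accumulation}
Vertices can accumulate only at an endpoint of the interval. After translating, and possibly reversing time, consider a trajectory $x(t)$ for $0<t\le t_0$, where $t_0\le1$ and $x(0+)=0$. We may intersect the mirrors with a large open ball. In this section Hardy fields initially consist of germs at $t=0+$, by way of the variable $1/t$.

\begin{prop}[Convergence after magnification]\label{converge}
Suppose that $\gamma$, $m>0$ and $t$ lie in a common Hardy field. If $u=(x-\gamma)/m$ is bounded as $t\downarrow0$, then it converges.
\end{prop}

\pf
If $m\succ t$, then $x/m\to0$ and the result is clear. Assume therefore that $m\preceq t$, and change to the variable $s=-\log m$; this takes Hardy fields to Hardy fields. Let $K$ be the countable Hardy field generated by $t$, $\gamma$ and $m$.

\smallskip\noindent{\em Step 1: the magnified motion.}
Put
\[
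\tau=-\dot t,\qquad\Lambda=\tau/m,\qquad c=1+\Lambda^\dagger.
\]
Since $m\preceq t\prec1$ and $\gamma\preceq t$, we have $1\preceq\Lambda\preceq e^s$ and $\dot\gamma\preceq\tau$. Between vertices $\dot x/\tau$ is constant, which amounts to
\[
\ddot u=c\,\dot u-\nabla W(u),\quad\mbox{where}\quad
W(u)=\Lambda\ip{(\dot\gamma/\tau)^{\displaystyle\cdot}}{u}+\tfrac{c-1}2|u|^2.
\]
The coefficients of $W$ and the kinetic energy $\kappa=\frac12|\dot u|^2$ are $O(\Lambda^2)$.

Suppose that $u$ does not converge. We apply Proposition \ref{test} to the interval
\[
\Phi(s)=\big[\,W(u)+0.9\kappa,~W(u)+1.1\kappa\,\big],
\]
using one-sided derivatives at vertices. Consider $K$-hardian germs $\lambda$ and $\rho>0$ with $\dist(\lambda,\Phi)=O(\rho)$. We prove two claims:
\begin{itemize}
\item[(a)] $\rho$ is not integrable;
\item[(b)] $\dist(\lambda+\theta\rho,\Phi)=o(\rho)$ for some real $\theta$.
\end{itemize}
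By (b) and Proposition \ref{test}, some $K$-hardian $\lambda$ eventually lies in $\Phi$. Taking $\rho=s^{-2}$ then contradicts (a).

Both claims are clear if $\rho\succ\Lambda^2$. Adding $s^{-2}$ to $\rho$ if necessary, we may therefore assume $s^{-2}\preceq\rho\preceq\Lambda^2$. For some constant $C_0\ge1$ we have
\begin{equation}\label{near}
|\kappa+W(u)-\lambda|\le0.1\kappa+C_0\rho.
\end{equation}

\smallskip\noindent{\em Step 2: an almost monotone energy.}
Put
\[
f=(W-\lambda)/\rho,\qquad\beta=\lim\,(2\Lambda^\dagger-\rho^\dagger)\in[0,2],\qquad b=12C_0.
\]
Take $V$ and $\eps$ from Proposition \ref{track}(I), for the partition in Proposition \ref{impulse}, a ball containing the curve $u$ well inside, $\eta=0.01$, and large $M$. Define
\[
{\mathcal E}=\kappa-\ip{V(s,u)}{\dot u}+W(u)-\lambda.
\]
Between vertices, with $\dot V$ denoting the derivative along the curve,
\[
\rho\,({\mathcal E}/\rho)^{\displaystyle\cdot}=(2c-\rho^\dagger)\kappa-(c-\rho^\dagger)\ip V{\dot u}-\ip{\dot V}{\dot u}+\rho\big(\partial_sf+\ip{\nabla f}V\big).
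\]

We estimate each term. First, $2c-\rho^\dagger\to\beta+2$, and $c-\rho^\dagger$ is bounded. Next, (\ref{mono}) gives $\ip{\dot V}{\dot u}\le2\eta\kappa+\eps|\dot u|$. Finally, if $|f|>b$, then (\ref{near}) gives $\rho|f|\le1.2\kappa$. Using (\ref{pot}) and $\beta\le2$, we deduce
\[
\rho\,({\mathcal E}/\rho)^{\displaystyle\cdot}\ge1.5\kappa-C\eps|\dot u|-\eps\rho.
\]

Now put $\sigma=\rho+\eps$ and $\omega=\rho/\sigma$. Since $s^{-2}\preceq\omega\le1$, the derivative $\dot\omega$ is integrable and $\omega^\dagger\to0$. By (\ref{near}), $|{\mathcal E}|\le0.1\kappa+C_0\rho+\eps|\dot u|$. Differentiating ${\mathcal E}/\sigma=\omega\,{\mathcal E}/\rho$ and using $\eps^2/\sigma\le\eps$, we obtain
\begin{equation}\label{energy}
({\mathcal E}/\sigma)^{\displaystyle\cdot}\ge\kappa/\sigma-C(\eps+|\dot\omega|),\qquad|{\mathcal E}/\sigma|\le0.2\,\kappa/\sigma+C.
\end{equation}

At a vertex, the impulse is orthogonal to the mean of the incoming and outgoing velocities. The jump in ${\mathcal E}/\sigma$ is therefore, up to a fixed sign, $\ip JX$, where
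\[
X=\frac{\tau}{m^2\sigma}\big(\dot\gamma+m(V-u)\big).
\]
Cut this field off near the boundary of the ball, and view it as a function of $(t,x)$ for times corresponding to $[s,s+1]$. Its size and Lipschitz constant are $O(e^{4s})$. By (\ref{tang}), its distance to $T(x)$ is $O(e^{(3-M)s})$. For large $M$, Proposition \ref{impulse} shows that the jumps in any subinterval of $[s,s+1]$ sum to $O(e^{-s})$. Removing them changes ${\mathcal E}/\sigma$ by $o(1)$, and leaves a locally absolutely continuous function $g$ that still satisfies (\ref{energy}).

\smallskip\noindent{\em Step 3: the two claims.}
By (\ref{energy}) we have $\dot g\ge5g-C$. Since $g=O(\Lambda^2s^2)=O(e^{3s})$, it follows that $g$ is bounded above. The first inequality in (\ref{energy}) now shows that $g$ converges to a real number $\theta$, and that $\kappa/\sigma$ is integrable.

If $\rho$ were integrable, then so would be $|\dot u|\le\kappa/\sigma+\sigma$, and $u$ would converge. This proves (a). Consequently $\eps\prec\rho$, so $\sigma/\rho\to1$ and
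\[
|\kappa+W(u)-\lambda-\theta\rho|\le\eps|\dot u|+o(\rho)\le0.1\kappa+5\eps^2+o(\rho)=0.1\kappa+o(\rho).
\]
This is (b).
\finpf

\noindent{\bf Proof of Theorem \ref{main}\ \ }
By Proposition \ref{converge}, the hypothesis of Proposition \ref{test} holds for the singleton $\Phi(t)=\{x(t)\}$ and the field $K={\bf Q}(t)$. Hence the coordinates of $x$ lie in a Hardy field. In particular $x$ is differentiable for all small $t>0$, so its vertices do not accumulate at $0$.
\finpf

\end{document}
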